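\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Cp}{{\mathbb C}_p}
\newcommand{\PP}{{\mathbb P}^1}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\rH}{{\rm H}}
\newcommand{\an}{{\rm an}}
\newcommand{\oli}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\claim}[1]{\medskip\noindent{\it Claim #1.\/}\ }
\newcommand{\pfclaim}[1]{\smallskip\noindent{\it Proof of Claim #1\/}:\ }

\newtheorem{thm}{Theorem}

\begin{document}

\title{The abelian-by-central Hom-form of the birational anabelian conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that embeddings of function fields over a sub-$p$-adic field
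can be recovered from homomorphisms of Galois groups whose geometric
part is pro-$p$ and nilpotent of class two. The commutator subgroup
cannot be truncated further. Over finitely generated extensions of
$\Q_p$, we show that every such homomorphism, open or not, comes from
a place. The proof includes transcendence degree one, and uses neither
Mochizuki's theorem nor $p$-adic Hodge theory.\footnote{{\it 2020
Mathematics Subject Classification.} Primary 12F10, 14G32; Secondary
11S20, 14G22, 14H30.}
\end{abstract}

\section{Introduction}

\subsection{Anabelian geometry with small Galois groups}

In his 1983 letter to Faltings \cite{G}, Grothendieck predicted that
embeddings of finitely generated fields can be read off from open
homomorphisms of their Galois groups. He attributed this rigidity to
the fact that geometric fundamental groups are very far from abelian.
For function fields over a sub-$p$-adic field, the prediction was
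confirmed by Mochizuki \cite{M1} by means of $p$-adic Hodge theory. For
curves he needed only the maximal pro-$p$ quotient of the geometric
Galois group, and Corry and Pop \cite{CP} deduced from his theorem
that this quotient suffices in every dimension. Mochizuki also gave
truncated versions \cite[\S18]{M1}, which use solvable quotients of
derived length at least five.

Bogomolov \cite{B} proposed that a single layer of commutators should
already be enough. His program concerns isomorphisms, in transcendence
degree at least two over an algebraically closed field; see \cite{BT},
\cite{P2}, and the recent preprint \cite{OA}. Over arithmetic base
fields, isomorphisms have been recovered by Kummer theory \cite{M2},
and from solvable and metabelian quotients of fundamental groups
\cite{Y}, \cite{Met}. In the same spirit, Pop \cite{P1} refined
Koenigsmann's birational $p$-adic section theorem \cite{K} to a
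$\Z/p$-metabelian statement; see also \cite{P3}.

Homomorphisms present a difficulty which isomorphisms do not. The
pullback of the Kummer class of a function is an infinite product
$\prod g_n^{p^n}$, which may have infinitely many zeros and poles, with
$p$-adic multiplicities. Mochizuki's method works instead with the Tate
modules of Jacobians of coverings, but these are not visible in a
quotient of class two. Our purpose is to overcome this difficulty, and
so to prove the Hom-form with the one layer of commutators that
Bogomolov proposed.

\subsection{Statement of the Theorems}

Let $p$ be any prime and let $k$ be a sub-$p$-adic field, that is, a
subfield of a finitely generated extension of $\Q_p$. For a regular
function field $K|k$, let $\widetilde K$ be a maximal pro-$p$ extension
of $K\oli k$, and put $\Pi_K=\Gal(\widetilde K|K)$ and
$\Delta_K=\Gal(\widetilde K|K\oli k)$. We work with the quotients
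$$
\Pi^a_K=\Pi_K/[\Delta_K,\Delta_K],\qquad
\Pi^c_K=\Pi_K/[\Delta_K,[\Delta_K,\Delta_K]],
$$
both of which surject onto the absolute Galois group $G_k$. All
subgroups are closed and all homomorphisms continuous. If $L|k$ is a
second regular function field, call a $G_k$-homomorphism
$\Phi:\Pi^a_L\to\Pi^a_K$ {\it liftable\/} if it is induced by a
homomorphism $\Pi^c_L\to\Pi^c_K$. A $k$-embedding $\imath:K\to L$
defines an open liftable homomorphism $\Phi_\imath$, up to conjugation
by $\Delta_K^{\rm ab}$.

\begin{thm}\label{main}
For regular function fields $K$ and $L$ over a sub-$p$-adic field $k$,
the map $\imath\mapsto\Phi_\imath$ is a bijection
$$
\Hom_k(K,L)\longrightarrow
\{\hbox{open liftable $G_k$-homomorphisms }\Pi^a_L\to\Pi^a_K\}
\big/\Delta_K^{\rm ab}.
$$
\end{thm}

Write $\wh K=\varprojlim K^\times/K^{\times p^n}$. Kummer theory
identifies $\wh K$ with $\rH^1(\Pi^a_K,\Z_p(1))$, so that $\Phi$ induces
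a map $\Phi^*:\wh K\to\wh L$.

\begin{thm}\label{places}
Suppose that $k$ is finitely generated over $\Q_p$. For every liftable
$G_k$-homomorphism $\Phi:\Pi^a_L\to\Pi^a_K$, there is a unique
$k$-place $\wp:K\to L\cup\{\infty\}$ such that $\Phi^*(t)=\wp(t)$ in
$\wh L$ whenever $\wp(t)\neq0,\infty$.
\end{thm}

We make three comments before turning to the proof. First,
Theorem~\ref{main} becomes false if the commutator layer is replaced by
its quotient of exponent $p^n$, for any $n\geq1$. Indeed, let
$K=L=k(T)$, so that $\Pi_K=\Delta_K\rtimes G_k$, and let $r=1+2p^n$. On
a pro-$p$ group of class two whose commutators are killed by $p^n$, the
$r$-th power map is an automorphism, and it commutes with all other
automorphisms. It therefore extends to the semidirect product. An
embedding inducing it would satisfy $\imath(T)=cT^r$ and
$\imath(T)-1=c'(T-1)^r$, which is absurd.

Second, Mochizuki's theorem enters \cite{CP} only through the relation
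$(\dag')$ of that paper, which follows from Theorem~\ref{main}. Thus
the pro-$p$ birational Hom-form is now independent of $p$-adic Hodge
theory.

Third, for $L=k$, Theorem~\ref{places} is an abelian-by-central form of
the birational section conjecture. We prove nothing about sections over
number fields.

\section{Proof of Theorems \ref{main} and \ref{places}}

For a field $M$ of characteristic zero put $M_0=M\cap\oli\Q$. A
{\it M\"obius function\/} is an element of $M_0(T)$ of degree one. We
divide the proof into two parts:
\begin{enumerate}
\item[i)] Let $M|\Q_p$ be finitely generated, and let
$\rho:G_M\to\Pi^c_{\Q(T)}$ be a homomorphism over $G_\Q$. Then there is
a unique $\tau\in\PP(M)$ such that
$$
\rho^*f=f(\tau)\ \hbox{ in }\wh M\quad
\hbox{for all M\"obius functions $f$ with $f(\tau)\neq0,\infty$.}
\leqno{(\dag)}
$$
\item[ii)] The points $\tau$ attached to the elements of $K$ form a
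place. If $\Phi$ is open, this place is an embedding into $L$ which
induces $\Phi$.
\end{enumerate}

The main case of i) is that of a curve. There we first find the values
of $\tau$ at closed points, using Steinberg relations in the tradition
of \cite{B} and \cite{KS}. These values impose differential equations
on the classes $\rho^*f$. As in \cite{M1}, algebraicity finally comes
from holomorphic differentials on a covering, but we construct them by
gluing on semistable models. The Kummer-theoretic framework is that of
\cite{CP}.

We begin with four standard facts. Let $k$ be sub-$p$-adic, and let
$L|k$ be a regular function field with smooth projective model $B$.

\smallskip
a) The kernel of $k^\times\to\wh k$ is the finite group $\mu'$ of roots
of unity of order prime to $p$ \cite[\S2]{CP}. The torsion of $\wh k$
is $\mu_{p^\infty}(k)$. The map $\wh k\to\wh{k'}$ is injective for
every finitely generated extension $k'|k$.

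For the last two assertions, use that $\Z_p(1)$ has no invariants under
open subgroups of $G_k$, and that $k'^\times/k^\times$ is free if
$k'|k$ is regular.

\smallskip
b) An element of $\wh L$ has an order in $\Z_p$ along each prime
divisor of $B$. If all these orders vanish, it lies in $\wh k$.

Indeed, the obstruction lies in the Tate module of $\Pic(B)$, and the
torsion of $\Pic(B)$ is finite over a sub-$p$-adic field.

\smallskip
c) Let $k_1|k$ be any extension and $\tau\in k_1(B)$ nonconstant. If
the divisors of $\tau$ and $\tau-1$ are defined over $k$, then
$\tau\in L$.

Indeed, $\tau=\gamma g$ and $\tau-1=\gamma'g'$ with $g,g'\in L$
linearly independent over $k$ and $\gamma,\gamma'\in k_1$. As
$\gamma g-\gamma'g'=1$, linear disjointness gives $\gamma\in k$.

\smallskip
d) For $f\in L\setminus\{0,1\}$, the Steinberg relation
$f\cup(1-f)=0$ holds in $\rH^2(\Pi^c_L,\Z/p^n(2))$.

Indeed, it holds for $G_L$ \cite{Ta}. So the two Kummer cocycles fit
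into an upper triangular representation $G_L\to{\rm GL}_3(\Z/p^n)$,
with powers of the cyclotomic character on the diagonal. This
representation is unipotent on $G_{L\oli k}$, and hence factors through
$\Pi^c_L$.

\bigskip\noindent
{\bf Proof of i):} The point $\tau$ is already determined by the
functions $f=(T-a)/(T-b)$ with $a,b\in\Q$: if $\tau\neq\tau'$, then
$f(\tau)/f(\tau')$ takes infinitely many values, whereas $\mu'$ is
finite. By this uniqueness and a), we are free to replace $M$ by a
finite Galois extension. In particular we assume $\mu_p\subset M$.
Throughout, $E$ is the algebraic closure of $\Q_p$ in $M$, with
normalized valuation $v$ and maximal ideal $\mm$. The countable field
$E_0$ is dense in $E$, and we pick a uniformizer $\pi\in E_0$.

\claim{1} Assertion i) holds if $M=E$.

\pfclaim{1} Let $V=E^\times/E^{\times p}$, let $(\ ,\ )$ be the Hilbert
symbol, and let $s:E_0(T)^\times\to V$ be the reduction of $\rho^*$. By
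d), $(s(f),s(1-f))=1$ for all $f\neq0,1$. Put $m=p\,v(p)/(p-1)$, a
multiple of $p$, and let $V^i$ be the image of $1+\mm^i$ in $V$. Then
$V^1$ is the image of the units, $V^m$ has order $p$, $V^{m+1}=1$, and
$(V^i)^\perp=V^{m+1-i}$ for $1\leq i\leq m$ (see \cite{FV}). Call a
M\"obius function $f$ {\it integral\/} if $s(1-\alpha f)=1$ for all
$\alpha\in E_0$ with $v(\alpha)>m$.

{\it Integral functions exist.} As $V$ is finite, there are $u\in V$
and a disc $D\subset E$ in which the set of $a\in E_0$ with $s(T-a)=u$
is dense. Let $b\in D\cap E_0$ and $u'=s(T-b)$. For such $a\neq b$, the
Steinberg relation for $(T-a)/(b-a)$ reads
$$
\big(u/(b-a),\,u'/(a-b)\big)=1 .
$$
Expanding, we see that $(u'/u,a-b)$ does not depend on $a$. Since $a-b$
runs through all of $V$, we get $u'=u$. Hence $\pi^n/(T-b)$ is integral
for large $n$.

{\it If $f$ is integral, so is $(f-\lambda)/\pi$ for some
$\lambda\in E_0\cap\OO_E$.} For nonzero $\alpha,\beta\in E_0\cap\mm$,
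the Steinberg relation for $(1-\beta)/(1-\alpha\beta f)$ expands to
$$
\big(1-\beta,\ s(1-\alpha f)\big)=
\Big(s(1-\alpha\beta f),\ \frac{-\beta\,s(1-\alpha f)}{1-\beta}\Big).
\leqno{(1)}
$$
The right side is trivial when $v(\alpha\beta)>m$. Therefore
$s(1-\alpha f)\in V^{v(\alpha)}$. In particular
$s(1-\pi f)=1-\pi\lambda$ in $V$ for some $\lambda\in E_0\cap\OO_E$.
Take $\alpha=\pi$ and $v(\beta)=m-1$, and compare (1) with the same
identity for the constant $\lambda$ in place of $f$. The elements
$s(1-\pi\beta f)$ and $1-\pi\beta\lambda$ of $V^m$ have the same symbol
with an element of valuation $m-1$, so they are equal. Thus
$s(1-\gamma f)=1-\gamma\lambda$ whenever $v(\gamma)\geq m$. For such
$\gamma$, put $\gamma'=\gamma/(1+\gamma\lambda)$. Then, as required,
$$
s\big(1-\gamma(f-\lambda)\big)=(1+\gamma\lambda)\,s(1-\gamma'f)
=(1+\gamma\lambda)(1-\gamma'\lambda)=1 .
$$

Starting from an integral $f$ and iterating, we obtain
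$\lambda_n\in E_0$, converging to some $\xi\in\OO_E$, such that
$(f-\lambda_n)/\pi^n$ is integral. For $c\in E_0$ with $c\neq\xi$, and
$n$ large,
$$
s(f-c)=(\lambda_n-c)\,s\Big(1-\frac{f-\lambda_n}{c-\lambda_n}\Big)=\xi-c .
$$
So $\tau=f^{-1}(\xi)$ satisfies $(\dag)$ modulo $p$-th powers. No other
point $\tau'$ does, because $g(\tau)/g(\tau')$ runs through all of $V$
as $g$ runs through the M\"obius functions.

Next suppose $\mu_{p^n}\subset E$, and use the Hilbert symbol of order
$p^n$. Fix $b\neq\xi$ in $E_0$. For $a\neq\xi$ in $E_0$ close to $\xi$,
the class $\rho^*(f-a)/(b-a)$ is orthogonal to $\rho^*(f-b)/(\xi-b)$.
The former classes cover $V$, so they generate
$E^\times/E^{\times p^n}$. Hence $(\dag)$ holds modulo $p^n$-th powers.

Finally, apply all this to $E_n=E(\mu_{p^n})$. The resulting point is
$E$-rational by uniqueness. It equals $\tau$, since otherwise every
element of $E$ would be a $p$-th power in $E_n$, although $\dim V\geq3$
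and $\Gal(E_n|E)$ has rank at most two. Consequently, for a M\"obius
function $g$ with $g(\tau)\neq0,\infty$, the class $\rho^*g/g(\tau)$
lies in $\rH^1(\Gal(E(\mu_{p^\infty})|E),\Z_p(1))$, which is a torsion
group. It is therefore in $\mu_{p^\infty}(E)$. It is also a $p^n$-th
power for $p^n=\#\mu_{p^\infty}(E)$, so it is trivial. $\Box$

\medskip
From now until Claim 6, $M=E(B)$ for a smooth projective curve $B$. Put
$F_c=\rho^*(T-c)\in\wh{M(c)}$ for $c\in\oli\Q$.

Let $E'|E$ be finite, and let $z\in B(E')$ have local parameter $y$. A
{\it section at $z$\/} is a section of $G_{E'((y))}\to G_{E'}$. Composing
it with $\rho$ and applying Claim~1, we get a point of $\PP(E')$, which
we call the {\it value\/} of the section. A function $g$ which is
invertible at $z$ pulls back along the section to $g(z)$, while $y$ can
be made to pull back to any $u\in\wh{E'}$. If $\ord_z\rho^*f\neq0$ and
$v(u)\in\Z_p$ avoids a countable set, then the pullback of $\rho^*f$
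has valuation outside $\Z$. By $(\dag)$, the value is then a zero or
pole of $f$. This proves:

\smallskip
e) At every $z$ there is a section whose value is a zero or pole of
each M\"obius function $f$ with $\ord_z\rho^*f\neq0$.

\smallskip
Let $B^\an$ be the Berkovich curve attached to $B_{\Cp}$. We call its
points $\eta$ of type~2 {\it Gauss points}, and write $\HH(\eta)$ for
the completion of $\Cp(B)$ at $\eta$. We use the correspondence between
skeleta and semistable models \cite{BPR}, allowing skeleta to contain
rays ending at points of $B(\Cp)$, together with the following two
facts.

\smallskip
f) Differentials of any degree over $\HH(\eta)$ carry a norm
$\|\cdot\|_\eta$, defined by the dualizing sheaf of any semistable model
having $\eta$ as a vertex. It satisfies $\|d\log g\|_\eta\leq1$. The
norm of a rational differential is continuous on skeleta, and
$\|dy/y\|=1$ on the skeleton of an annulus or punctured disc with
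coordinate $y$. (See \cite{Te}.)

\smallskip
g) For a finite covering $Z\to B_{\Cp}$, any skeleton of $B^\an$ can be
enlarged to a skeleton $\Gamma$ whose preimage is a skeleton of $Z^\an$
\cite{ABBR}. In particular, if $Z$ splits completely at all Gauss
points of a closed subgraph $\Gamma_0\subset\Gamma$, then it is a
topological covering over the part of $B^\an$ retracting to $\Gamma_0$.

\smallskip
By f), $d\log$ extends by continuity to $\wh M$ at each Gauss point. We
put
$$
\omega_c=d\log F_c\quad(c\in\oli\Q),\qquad\omega_\infty=0 .
$$
If $g$ represents $F_c$ modulo $p^N$-th powers, then
$\|\omega_c-d\log g\|_\eta\leq|p|^N$ for all $\eta$.

Fix a Gauss point $\eta$. After enlarging $E$, it lies over the generic
point of the geometrically irreducible special fiber of a smooth affine
$\OO_E$-model $\mathcal U$ of $M$, with an \'etale coordinate $y$. Let
$M_\eta\subset\HH(\eta)$ be the completion of $M$, with valuation ring
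$\OO_\eta$ and residue field $\kappa$. Let
$\theta:\OO_\eta\to\OO_\eta[[h]]$ be the Taylor expansion, given by
$y\mapsto y+h$. The homomorphism
$$
\delta:M_\eta^\times\to1+h\,\OO_\eta[[h]],\qquad\delta(g)=\theta(g)/g,
$$
extends by continuity to $\wh{M_\eta}$, and
$\delta(F)'/\delta(F)=\theta(d\log F/dy)$.

\claim{2} If $F\in\wh{M_\eta}$ and $d\log F=0$, then $F\in\wh E$.

\pfclaim{2} We have $\delta(F)=1$, and we may assume that $F$ has
valuation zero. The reduction $\oli\delta:\wh\kappa\to1+h\kappa[[h]]$
is injective. Indeed, a nontrivial element of $\wh\kappa$ has the form
$G^{p^r}$ with $G$ not a $p$-th power; the linear term of
$\oli\delta(G)$ is then nonzero, and $1+h\kappa[[h]]$ is torsion free.
So $F$ has trivial image in $\wh\kappa$. As $\kappa^\times$ has no
$p$-torsion and $1+\pi\OO_\eta$ is $p$-adically complete, $F$ is an
element of $1+\pi\OO_\eta$, and $\theta(F)=F$.

By the injectivity of $\oli\delta$, every $g\in\OO_\eta$ with
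$\theta(g)=g$ reduces to a constant. Subtracting a lift of this
constant, dividing by $\pi$ and repeating, we get $g\in\OO_E$. $\Box$

\claim{3} At each Gauss point $\eta$ one of the following holds:
\begin{enumerate}
\item[(A)] all the $\omega_c$, $c\in\PP(\oli\Q)$, are equal, with at
most one exception;
\item[(B)] there is a nonconstant $\tau_\eta\in M_\eta$ such that
$F_c=\tau_\eta-c$ in $\wh{M_\eta(c)}$ for all $c\in\oli\Q$.
\end{enumerate}

\pfclaim{3} The two cases are distinguished by the $\omega_c$ with
$c\in\Q$, and in case (B) we have
$\tau_\eta=\omega_1/(\omega_1-\omega_0)$. As $E$ may be taken
arbitrarily large, it suffices to treat $c\in\PP(E_0)$.

Every residue disc of $\mathcal U$ may meet the support of $F_c$, so we
pass to a generic disc. Choose points $z_i\in{\mathcal U}(\OO_{E_i})$,
$i\geq1$, with $E_i|E$ unramified, lying over distinct closed points of
the special fiber. For $h\in\mm$, let $z_i(h)$ be the point in the same
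residue disc with coordinate $y(z_i)+h$. Fix a nonprincipal ultrafilter
on the indices $i$, and let $R$ be the inverse limit over $n$ of the
ultraproducts of the rings $\OO_{E_i}/\pi^n$. It is a complete discrete
valuation ring with uniformizer $\pi$ and perfect residue field. Let
$E^*$ be its fraction field. Evaluation at the points $z_i(h)$ gives an
isometric embedding
$$
e_h:M_\eta\to E^*,\qquad e_h(g)=\big(e_0\theta(g)\big)(h).
$$
Choose a section at each $z_i(h)$. Their values define a point
$x_h\in\PP(R)=\PP(E^*)$. Applying Claim~1 modulo $p^n$-th powers for
each $n$, we obtain
$$
e_h(\rho^*f)=f(x_h)\ \hbox{ in }\wh{E^*}\qquad
\hbox{for M\"obius $f$ with }f(x_h)\neq0,\infty .
\leqno{(2)}
$$
Define $\log$ on $\wh{E^*}=\pi^{\Z_p}\times(1+\pi R)$ by $\log\pi=0$.
For $F\in\wh M$ we have $e_h(F)=e_0(F)\cdot(e_0\delta(F))(h)$. So
$\log e_h(F)$ is given by a convergent power series in $h\in\mm$, with
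derivative $e_h(d\log F/dy)$.

For $f=1+p^2T$ or $f=1+p^2/T$, the set $A$ of those $h$ with
$f(x_h)\in1+p^2R$ is uncountable. On $A$, relation (2) gives
$f(x_h)=\exp(\log e_h(\rho^*f))$. Replace $A$ by an uncountable subset
contained in a small disc. Then $x_h=X(h)$ on $A$, for a meromorphic
function $X$ on this disc. After discarding countably many points, $A$
has no isolated point, so that identities valid on $A$ may be
differentiated.

If $X$ is constant, then (2) gives $d\log\rho^*f=0$ whenever
$f(X)\neq0,\infty$, and this is (A). Otherwise we may also assume that
$X(h)\notin\PP(E_0)$ and $X'(h)\neq0$ on $A$. Differentiating the
logarithm of (2), we find
$$
e_h(\omega_c/dy)=X'(h)/(X(h)-c),\qquad h\in A,\ c\in E_0 .
$$
Thus $\tau_\eta=\omega_1/(\omega_1-\omega_0)\in M_\eta$ is defined, and
$e_h(\tau_\eta)=X(h)$ on $A$. Differentiating once more gives
$e_h(d\tau_\eta/dy)=X'(h)$, whence $\omega_c=d\log(\tau_\eta-c)$. By
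Claim~2, $F_c/(\tau_\eta-c)$ lies in $\wh E$. It is trivial by (2),
because $\wh E$ injects into $\wh{E^*}$. $\Box$

\claim{4} If (A) holds at every Gauss point, then $(\dag)$ holds with
$\tau$ constant.

\pfclaim{4} Let $x_1,x_2$ be the values of sections at two distinct
points $z_1,z_2$. We first show that $x_1=x_2$. Enlarge $E$ so that
these four points are rational, and so that $G_E$ fixes pointwise a
skeleton containing a path $I$ from $z_1$ to $z_2$. At a Gauss point of
$I$, the exceptional $c$ in (A), if there is one, is fixed by $G_E$.
So if $c,c'\in\oli\Q\setminus E$ are distinct, then
$\omega_c=\omega_{c'}$ at all Gauss points of $I$.

Put $f=(T-c)/(T-c')$ and $E'=E(c,c')$, and let $g\in E'(B)$ represent
$\rho^*f$ modulo $p^n$-th powers. By Claim~2, the covering $w^{p^n}=g$
splits completely at every Gauss point of $I$. In particular it is
unramified at $z_1$ and $z_2$, and we may take $g$ invertible there. By
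g), the preimage of $I$ consists of $p^n$ disjoint paths. They identify
the fibers over $z_1$ and $z_2$ as $\mu_{p^n}$-torsors with
$G_{E'}$-action. Hence $g(z_1)/g(z_2)$ is a $p^n$-th power in $E'$. As
$n$ is arbitrary, $f(x_1)/f(x_2)$ is a root of unity in $E'$. Letting
$c$ vary in $c'+\Q$, we conclude that $x_1=x_2$.

So all sections have the same value $\tau$, and we may assume that
$B(E)\neq\emptyset$. If $f(\tau)\neq0,\infty$, then $\rho^*f\in\wh E$ by
e) and b). Pulling back along a section gives $\rho^*f=f(\tau)$. $\Box$

\medskip
The next claim removes the singularities. Let $B'\to B_{\Cp}$ be the
finite \'etale covering whose analytification is the topological
covering of $B^\an$ with group $\rH_1(B^\an,\Z/p)$.

\claim{5} Let $\varepsilon=|p|^r$ with $r\geq1$, and let $P$ be a
rational section of $\Omega^{\otimes p}$ on $B_{\Cp}$. Suppose that:
\begin{itemize}
\item[--] at each $z\in B(\Cp)$, with local parameter $y$, one has
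$P=g\,(dy/y)^p$ with $g$ regular at $z$ and $|g(z)|<\varepsilon^p$;
\item[--] $\|P\|_\eta\leq1$ at each Gauss point $\eta$, and $P$ is the
$p$-th power of a differential over $\HH(\eta)$ whenever
$\|P\|_\eta\geq\varepsilon^p$.
\end{itemize}
Then for every finite set $S$ of Gauss points of $B'$, there is
$\beta\in\rH^0(B',\Omega)$ with $\|P-\beta^p\|_\eta\leq\varepsilon$ for
all $\eta\in S$.

\pfclaim{5} We may assume $P\neq0$. Let $Z$ be the covering on which a
$p$-th root of $P$ is extracted. Choose $\Gamma$ as in g), containing
the image of $S$ and the zeros and poles of $P$. The function $\|P\|$
is continuous on $\Gamma$ and monomial on each edge, and on each ray
its limit is less than $\varepsilon^p$. Hence
$$
\Gamma_0=\{\eta\in\Gamma:\ \|P\|_\eta\geq\varepsilon^p\}
$$
is a finite subgraph without rays, whose boundary points are Gauss
points. By g), over the part of $B^\an$ retracting to $\Gamma_0$, the
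covering $Z$ is given by a class in $\rH^1(\Gamma_0,\mu_p)$. Since
$\Gamma$ is a graph, this class extends to $\Gamma$, and so it dies in
$B'$. Let $\Gamma_0'\subset\Gamma'$ be the preimages of the two graphs
in $B'^{\,\an}$. We conclude that $P=\alpha^p$ for an analytic
differential $\alpha$ on the set $U$ of points retracting to
$\Gamma'_0$.

Choose a vertex set on $\Gamma'$ containing $S$, the boundary of
$\Gamma'_0$, and a point beyond $\Gamma'_0$ on each ray. Let
$\mathfrak B$ be the corresponding semistable formal model of $B'$, with
dualizing sheaf $\omega_{\mathfrak B}$. Let $\mathfrak U$ be the open
subset obtained by deleting the components at which
$\|P\|<\varepsilon^p$, and $\mathfrak V$ the one obtained by deleting
those at which $\|P\|>\varepsilon^p$. No edge joins vertices of these
two kinds, so $\mathfrak U$ and $\mathfrak V$ cover $\mathfrak B$. The
generic fiber of $\mathfrak U$ is $U$.

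As the special fiber is reduced, integrality can be tested at the
vertices. Therefore $\alpha\in\omega_{\mathfrak B}({\mathfrak U})$, and
$\alpha$ is divisible by $p^r$ on ${\mathfrak U}\cap{\mathfrak V}$. So
$\alpha$ on $\mathfrak U$ and $0$ on $\mathfrak V$ glue to a global
section of $\omega_{\mathfrak B}/p^r$. Since
$\rH^1({\mathfrak B},\omega_{\mathfrak B})$ is torsion free, this
section lifts to some $\beta\in\rH^0({\mathfrak B},\omega_{\mathfrak B})$.
At the vertices in $\Gamma'_0$ we have $\|\alpha-\beta\|\leq\varepsilon$,
and at the others $\|\beta\|\leq\varepsilon$ and $\|P\|<\varepsilon^p$.
In both cases $\|P-\beta^p\|\leq\varepsilon$. $\Box$

\claim{6} If (B) holds at some Gauss point, then $(\dag)$ holds with
$\tau$ nonconstant.

\pfclaim{6} After a finite extension of $M$, we may assume that
$F_0,F_1,\dots,F_{2p}$ are $p$-th powers in $\wh M$. At each Gauss point
consider
$$
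Q=(\omega_0-\omega_1)(\omega_2-\omega_3)\cdots
(\omega_{2p-2}-\omega_{2p-1}).
$$
In case (A) we have $Q=0$. In case (B),
$$
Q=(-d\tau_\eta)^p\Big/\prod_{c=0}^{2p-1}(\tau_\eta-c),
$$
and this is a nonzero $p$-th power, since each $\tau_\eta-c=F_c$ is one.

Let $r\geq1$ and $N=pr+3$. For $0\leq j<p$, choose $g_j\in M^\times$
representing $F_{2j}/F_{2j+1}$ modulo $p^N$-th powers, and put
$P=\prod_jd\log g_j$. Then $\|P\|\leq1$ and $\|P-Q\|\leq|p|^N$
everywhere. If $\|P\|_\eta\geq|p|^{pr}$, then $|Q/P-1|_\eta\leq|p|^3$,
so $P$ is also a $p$-th power over $\HH(\eta)$. By e), at any point $z$
at most one of the classes $F_{2j}/F_{2j+1}$ has nonzero order. So the
leading coefficient $\prod_j\ord_zg_j$ of $P$ is divisible by $p^N$.
Thus Claim~5 applies to $P$, and the curve $B'$ does not depend on $r$.

Let $r\to\infty$. On any finite set of Gauss points of $B'$, we find
that $Q$ is a limit of elements of $\rH^0(B',\Omega^{\otimes p})$. This
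space has finite dimension, and an element of it is determined by its
image at one Gauss point. Hence there is a single element of it which
agrees with $Q$ at all Gauss points. It is nonzero, so (B) holds
everywhere.

The same reasoning applies to the product $Q'$ obtained by replacing
$\omega_0$ with $\omega_{2p}$. Since
$$
Q/Q'=\frac{\tau_\eta-2p}{(1-2p)\,\tau_\eta},
$$
there is a rational function $\tau$ on $B'$ which equals $\tau_\eta$ at
every Gauss point. It is invariant under the covering group, so
$\tau\in\Cp(B)$.

Let $c\in E_0$, and let $g$ represent $F_c$ modulo $p^N$-th powers. Then
$d\log(g/(\tau-c))$ has norm at most $|p|^N$ at all Gauss points, so by
f) its residues are divisible by $p^N$. As $N$ is arbitrary, $F_c$ and
$\tau-c$ have the same divisor. Now c) gives $\tau\in M$, and b) gives
$F_c/(\tau-c)\in\wh E$. This constant is trivial by (B). $\Box$

\claim{7} Assertion i) holds in transcendence degree at least two.

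\pfclaim{7} Let $B$ be a smooth projective model of $M|E$. Choose
representatives of the $F_c=\rho^*(T-c)$, $c\in E_0$, modulo $p^n$-th
powers for all $n$. Their divisors have countably many components in
all. Call a smooth curve $Y\subset B$, cut out by hyperplanes over $E$,
{\it general\/} if it meets these components transversally and in
disjoint sets. As $E$ is uncountable, the general curves have Zariski
dense union. Embedding $M$ in a field of iterated Laurent series over
$E(Y)$, we get a homomorphism $G_{E(Y)}\to G_M$ which pulls $F_c$ back
to $F_c|_Y$. Claims 3, 4 and 6 give a point $\tau_Y\in\PP(E(Y))$.

Fix one such $Y$. The orders of $F_c$ can be read off from those of
$F_c|_Y$. So if $\tau_Y$ is constant, then $(\dag)$ holds with
$\tau=\tau_Y$, by b). Otherwise the divisor $D_c$ of $F_c$ is a finite
sum with integer coefficients, and $D_c|_Y={\rm div}(\tau_Y-c)$. The
class of $D_c$ in $\Pic(B)$ is divisible by every power of $p$, hence
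numerically trivial. By the Lefschetz theorem, restriction to $Y$ is
injective on numerically trivial classes. So $D_c={\rm div}(g_c)$, where
$g_c\in M$ and $g_c|_Y=\tau_Y-c$. By b), $F_c=g_c$ in $\wh M$.

On any other general curve $Y'$ we now have
$g_c|_{Y'}\in\mu'\cdot(\tau_{Y'}-c)$. So the product of the functions
$\zeta g_0-\zeta'g_c-c$, over $\zeta,\zeta'\in\mu'$, vanishes on a
Zariski dense set. One factor is therefore zero. For $c\neq0$,
restriction to $Y$ shows that it has $\zeta=\zeta'=1$. Thus $(\dag)$
holds with $\tau=g_0$. $\Box$

\bigskip\noindent
{\bf Proof of ii):} Let $\Phi:\Pi^a_L\to\Pi^a_K$ be liftable, and fix a
lift. Choose a finitely generated extension $k_1|\Q_p$ containing $k$,
with $k_1=k$ in the case of Theorem~\ref{places}, and let $M$ be the
fraction field of $L\otimes_kk_1$. Let $\phi:K^\times\to\wh M$ be the map
induced by $\Phi^*$. For $t\in K\setminus k$, the embedding
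$\Q(T)\to K$, $T\mapsto t$, gives a homomorphism
$$
G_M\to\Pi^c_L\to\Pi^c_K\to\Pi^c_{\Q(T)} .
$$
Let $\wp(t)\in\PP(M)$ be the point supplied by i), and put $\wp(t)=t$
for $t\in k$. By uniqueness, $\wp$ commutes with ${\rm PGL}_2(\Q)$.
Moreover $\phi(t)=\wp(t)$ whenever $\wp(t)\neq0,\infty$.

\claim{8} The map $\wp$ is a $k$-place.

\pfclaim{8} Let $z\in K\setminus\{0,1\}$. If $\phi(1-z)$ is given and
different from~$1$, then there are only finitely many possibilities for
$\phi(z)$. Indeed, $\wp(z)=0$ is excluded; $\wp(z)=1$ gives $\phi(z)=1$;
$\wp(z)=\infty$ gives $\phi(z)=-\phi(1-z)$; and otherwise $1-\wp(z)$ is
known up to $\mu'$.

Put $\OO=\{t:\wp(t)\neq\infty\}$, and suppose that $t,u\in\OO$ but
$tu\notin\OO$. For $a,b\in\Q^\times$ with $a\wp(t)\neq1$ and
$b\wp(u)\neq1$, let $z=(1-bu)/(1-abtu)$. Since
$\phi(1-abtu)=-ab\,\phi(tu)$, we have
$$
\phi(1-z)=\frac{\wp(t)-a^{-1}}{\phi(t)},\qquad
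\phi(z)=\frac{\wp(u)-b^{-1}}{a\,\phi(tu)} .
$$
Fixing $a$ with $\phi(1-z)\neq1$ and varying $b$, we contradict the
previous paragraph. So $\OO$ is closed under products. It also contains
$-1$, is stable under $t\mapsto1+t$, and contains $t$ or $1/t$ for each
$t\neq0$. Hence it is a valuation ring, with maximal ideal
$\wp^{-1}(0)$.

For $t,u\in\OO$ we now have $\wp(tu)\in\mu'\cdot\wp(t)\wp(u)$, by a).
Assuming, say, that $t/u\in\OO$ and writing $t+u=u(1+t/u)$, we get
$$
\wp(t+u)=\zeta\,\wp(t)+\zeta'\,\wp(u)
\qquad\hbox{for some }\zeta,\zeta'\in\mu' .
$$
Apply this to the pairs $(t+c,u-c)$ with $c\in\Q$. Two values of $c$
give the same $(\zeta,\zeta')$, which forces $\zeta=\zeta'$. So always
$\wp(t+u)=\zeta\,(\wp(t)+\wp(u))$ for some $\zeta\in\mu'$. The same
argument with the pairs $(t+c,u)$ shows that $\wp$ is additive. Finally,
$\wp(tu)+c\,\wp(u)\in\mu'\cdot(\wp(t)+c)\,\wp(u)$ for all $c\in\Q$, and
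the same argument shows that $\wp$ is multiplicative. $\Box$

\medskip
This proves Theorem~\ref{places}, the uniqueness of $\wp$ following
from that in i). From now on let $\Phi$ be open.

\claim{9} The place $\wp$ is a $k$-embedding $\imath:K\to L$, and
$\Phi^*(t)=\imath(t)$ in $\wh L$ for all $t\in K^\times$.

\pfclaim{9} Let $B$ be a smooth projective model of $L|k$, and let
$t\in K\setminus k$. The Kummer character of $t$ on $\Delta_K^{\rm ab}$
has infinite image, and $\Phi(\Delta_L^{\rm ab})$ is open in
$\Delta_K^{\rm ab}$. So $\Phi^*(t)\notin\wh k$, and by b), $\phi(t)$ has
nonzero divisor on $B_{k_1}$. In particular $\phi(1+t)\neq1$, so that
$\wp(t)\neq0$. Hence $\wp$ is an embedding $\imath:K\to M$. The divisors
of $\imath(t)$ and $\imath(t)-1$ are those of $\Phi^*(t)$ and
$\Phi^*(t-1)$, so $\imath(t)\in L$ by c).

By b), $\epsilon(t)=\Phi^*(t)/\imath(t)$ lies in $\wh k$, and it dies in
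$\wh M$. By d),
$$
\big(\epsilon(t)\,\imath(t)\big)\cup
\big(\epsilon(1-t)\,(1-\imath(t))\big)=0
\quad\hbox{in }\rH^2(L,\Z/p^n(2))\hbox{ for all }n .
$$
Take the residue along a prime divisor $D$ on which $1-\imath(t)$
vanishes, say to order $e$. It gives $\epsilon(t)^e=1$ in $\wh{k(D)}$.
By a), $\epsilon(t)$ is a root of unity of $p$-power order. As it dies
in $\wh M$, it is trivial. $\Box$

\claim{10} The homomorphisms $\Phi$ and $\Phi_\imath$ are conjugate
under $\Delta_K^{\rm ab}$.

\pfclaim{10} Claim 9 applies over every finite extension $k'|k$, and by
uniqueness the embedding it gives is the $k'$-linear extension of
$\imath$. So $\Phi$ and $\Phi_\imath$ induce the same map
$\wh{Kk'}\to\wh{Lk'}$. Consider the cocycle
$g\mapsto\Phi(g)\Phi_\imath(g)^{-1}$ on $\Pi^a_L$. It takes values in
$$
\Delta_K^{\rm ab}=\varprojlim_N\Hom(N,\Z_p(1)),
$$
where $N$ runs through the finitely generated $G_k$-stable subgroups of
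$(K\oli k)^\times/\oli k^\times$. If $k'|k$ is a finite Galois extension
over which generators of $N$ are defined, then the $N$-component of the
cocycle is a coboundary on $\Pi^a_{Lk'}$. This normal subgroup has no
invariants in $\Hom(N,\Z_p(1))$. So, by inflation--restriction, the
$N$-component is the coboundary on $\Pi^a_L$ of a unique element. These
elements are compatible, and their limit conjugates one homomorphism
into the other. $\Box$

\medskip
Thus $\imath\mapsto\Phi_\imath$ is surjective. It is injective because,
as at the start of the proof of i), the classes
$\Phi_\imath^*(t-c)$ with $c\in\Q$ determine $\imath(t)$.
Theorem~\ref{main} follows.

\end{document}
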